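# The sample complexity of multistage stochastic convex programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many conditional samples are needed to solve a $T$-stage stochastic convex program in dimension $d$ to accuracy $\varepsilon$. For every fixed $T$, up to logarithmic factors, the answer is
$$\varepsilon^{-2}\min\{d,\ \varepsilon^{-2},\ \beta/\varepsilon\}^{T-2},$$
where $\beta\in[1,\infty]$ is the smoothness constant of the cost-to-go functions. The lower bound holds for all adaptive randomized algorithms. In particular, multistage linear programs require $\Omega(\varepsilon^{-2(T-1)})$ samples, and superpolynomially many in $T$ even at constant accuracy. This proves, in the sampling model, the intractability predicted by Shapiro and Nemirovski. In contrast, $\widetilde O(\varepsilon^{-2})$ samples suffice in fixed dimension, and the dimension-free rate for smooth cost-to-go functions is exactly $\varepsilon^{-T}$.

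## 1. The problem and the results

### 1.1 Model

Let $B$ be the Euclidean unit ball of $\mathbb R^d$. A random process $\xi_2,\dots,\xi_T$, unaffected by decisions, has histories $h_t=(\xi_2,\dots,\xi_t)$, with $h_1$ empty. The stage costs $f_1(y)$ and $f_t(x,y,h_t)$ are proper, closed and jointly convex in the decisions. They equal $+\infty$ for $y\notin B$, and infinite values also encode coupling constraints. Put $V_{T+1}=0$ and
$$Q_t(x,h_t)=\min_y\{f_t(x,y,h_t)+V_{t+1}(y,h_t)\},\qquad V_t(x,h_{t-1})=\mathbb E[Q_t(x,h_t)\mid h_{t-1}].$$
The task is to minimize $F=f_1+V_2$. As usual, the data and selections are measurable and the expectations are finite.

We assume that every $Q_t(\cdot,h_t)$ is 1-Lipschitz on $\mathbb R^d$ and has a $\beta$-Lipschitz gradient, where $\beta\in[1,\infty]$. The case $\beta=\infty$ imposes no smoothness. In that case Lipschitz continuity on the feasible sets is enough (Lemma 3). Other radii and Lipschitz constants follow by scaling.

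An algorithm knows the costs but not the law of the process. In one *oracle call* it names a history $h_{t-1}$ and receives a fresh sample of $\xi_t$ given $h_{t-1}$. Let $N(T,d,\varepsilon,\beta)$ be the least number of calls with which a randomized algorithm can find, on every instance and with probability at least $2/3$, a point $\hat x$ satisfying $F(\hat x)\le\min F+\varepsilon$.

Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line.

### 1.2 Previous results

For $T=2$ the complexity is $\Theta(\varepsilon^{-2})$ [1]. Guigues [2] showed that stochastic mirror descent keeps this rate when the second stage is solved inexactly. He used inexact cuts and strong concavity of the dual function, which for right-hand-side coupling corresponds to smoothness of the value function.

For $T\ge3$, the known results are as follows.

- Shapiro and Nemirovski [3] argued that multistage programs are in general intractable. Their evidence was the scenario count of sample average approximation (SAA), roughly $(d/\varepsilon^2)^{T-1}$ [3, 4]. Reaiche [5] proved a comparable lower bound for SAA itself.
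- Lan and Zhou [6] obtained the dimension-free bound $O(\varepsilon^{-2(T-1)})$ by dynamic stochastic approximation (DSA). This rate has been called optimal, but the comparison is with SAA.
- Zhang and Jaillet [7] reach total error $O(\delta T)$ with $O(T\min\{e^{C/\delta^2},(C/\delta)^{2T}\})$ gradient calls.
- Şen, Hu and Kuhn [8] obtained $\widetilde O(\varepsilon^{-2})$ for nested expectations of finite-dimensional maps, covering optimal stopping and finite-state control. They set the goal of black-box multistage methods with complexity $\varepsilon^{-p}$, where $p$ is independent of $T$.

The known #P-hardness results [9] concern high accuracy and already hold for two stages. To my knowledge, no lower bound valid for all algorithms had shown that the exponent of $1/\varepsilon$ must exceed 2 in this model, for any $T$.

### 1.3 New results

**Theorem 1.** Let $T\ge2$, $d\ge1$, $0<\varepsilon\le1/4$ and $\beta\in[1,\infty]$. Put $\Lambda=T+\log(1/\varepsilon)$. Then
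$$N(T,d,\varepsilon,\beta)\ \ge\ \Big(\frac{c}{T^4}\Big)^{T-1}\,\frac1{\varepsilon^{2}}\,\min\Big\{d,\frac1{\varepsilon^{2}},\frac\beta\varepsilon\Big\}^{T-2}$$
and
$$N(T,d,\varepsilon,\beta)\ \le\ (CT^2)^{T-1}\,\frac1{\varepsilon^{2}}\,\min\Big\{d\Lambda^3,\frac1{\varepsilon^{2}},\frac\beta\varepsilon\Big\}^{T-2}.$$

For fixed $T$ this gives three regimes.

| Regime | Sample complexity |
|---|---|
| Nonsmooth, $d\ge\varepsilon^{-2}$ | $\Theta(\varepsilon^{-2(T-1)})$ |
| Fixed $\beta<\infty$, $d\ge\varepsilon^{-1}$ | $\Theta(\varepsilon^{-T})$ |
| $d\le\min\{\varepsilon^{-2},\beta/\varepsilon\}$ | $\widetilde\Theta(d^{T-2}\varepsilon^{-2})$ |

Thus the DSA rate is minimax optimal. The goal set in [8] is unattainable with dimension-free bounds, and is attained with $p=2$, up to logarithms, in fixed dimension. The lower bound and the last two upper bounds are new. The first upper bound is due to Lan and Zhou, and we recover it along the way.

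The hard nonsmooth instances are linear. Call a multistage linear program *normalized* if it has relatively complete recourse, decisions in the unit ball, and cost-to-go functions that are 1-Lipschitz on the feasible sets.

**Theorem 2.** For $\beta=\infty$, the lower bound of Theorem 1 holds for normalized linear programs. The following bounds also hold for such programs.

1. *Small stage problems.* Fix $T\ge3$ and $\eta>0$. As $\varepsilon\to0$, at least $\Omega(\varepsilon^{-2(T-1)+\eta})$ calls are needed even if every stage has $O(\varepsilon^{-2})$ variables and constraints.
2. *Constant accuracy.* For all large $T$, at least $2^{cT^{1/3}}$ calls are needed when $d=8T$ and $\varepsilon=1/20$.
3. *Constant dimension.* If $d=2^{13}$, $T\ge3$ and $\varepsilon\le2^{-T-7}$, at least $c\,2^T\varepsilon^{-2}$ calls are needed.

The lower bounds hide the optimal first decision by recursive secret sharing along the scenario tree. Linear constraints force the decision maker to bet consistently on the shares. A wrong first bet then loses on many leaves, although small sets of leaves reveal nothing about the secret.

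## 2. Extending and smoothing cost-to-go functions

Let
$$H(z)=\max_{|\lambda|\le1}\Big\{\langle\lambda,z\rangle-\frac{|\lambda|^2}{2\beta}\Big\}.$$
This is the Huber function, and it equals $|z|$ when $\beta=\infty$.

**Lemma 3.** Consider a program whose stage-$t$ decision lies in a compact convex set $X_t\subset B$, with each $Q_t(\cdot,h)$ finite on $X_{t-1}$. Suppose that at $m$ of the stages, $Q_t(\cdot,h)$ is $\ell$-Lipschitz on $X_{t-1}$, where $\ell\le1$. At these stages replace $f_t$ by
$$\tilde f_t(x,y,h)=\min_{u\in X_{t-1}}\{f_t(u,y,h)+H(x-u)\}.$$
Then the new cost-to-go functions at these stages are 1-Lipschitz on $\mathbb R^d$ with $\beta$-Lipschitz gradient, and
$$F-\frac{m\ell^2}{2\beta}\le\tilde F\le F.$$

*Proof.* At a modified stage, $\tilde Q_t$ is the infimal convolution of $H$ with a closed convex function of compact domain. Its conjugate is therefore $1/\beta$-strongly convex with domain in $B$. This gives the regularity.

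Suppose that $V_{t+1}-e\le\tilde V_{t+1}\le V_{t+1}$ on $X_t$. We have $H(0)=0$ and $H(z)\ge\ell|z|-\ell^2/(2\beta)$. Hence $Q_t-e-\ell^2/(2\beta)\le\tilde Q_t\le Q_t$ on $X_{t-1}$. Unmodified stages add no error, so backward induction completes the proof. ∎

For $\beta=\infty$, the modification leaves $F$ unchanged.

## 3. Lower bounds

### 3.1 Secret sharing

A *$(q,n,K,\rho)$-scheme* consists of an alphabet $\mathbb A$ of size $q$ and a distribution $\mu_a$ on $\mathbb A^n$ for each $a\in\mathbb A$. Writing $\mathcal C_a$ for the support of $\mu_a$, we require two properties.

- **Privacy.** The marginal of $\mu_a$ on any set of fewer than $K$ coordinates does not depend on $a$.
- **Distance.** If $a\ne a'$, any word of $\mathcal C_a$ and any word of $\mathcal C_{a'}$ differ in at least $\rho n$ coordinates.

The next two lemmas are standard in spirit; see [10] for secret sharing from random codes.

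**Lemma 4.** Let $0<\gamma\le1/2$, let $q\ge16/\gamma^2$ be a prime power, and let $n\ge1$. There is a $(q,n,K,1-\gamma)$-scheme with $K=\lfloor\gamma n/8\rfloor+1$.

*Proof.* Put $k=K-1$. If $k=0$, share $a$ as $(a,\dots,a)$. Otherwise $k\ge\gamma n/16$. Choose $\Gamma\in\mathbb F_q^{n\times3k}$ and $g\in\mathbb F_q^n$ independently and uniformly.

The probability that some $k$ rows of $\Gamma$ are linearly dependent is at most
$$\binom nk q^kq^{-3k}\le\Big(\frac{en}{kq^2}\Big)^k<\frac12.$$
Put $s=\lceil\gamma n\rceil\ge8k$. The probability that $g+\Gamma z$ has at least $s$ zeros for some $z$ is at most
$$q^{3k}\binom ns q^{-s}\le q^{3k}\Big(\frac e{\gamma q}\Big)^s\le q^{3k-s/2}<\frac12.$$

Fix $\Gamma$ and $g$ avoiding both events, and let $\mu_a$ be the law of $ag+\Gamma z$ for uniform $z$. Any $k$ coordinates are uniform, which gives privacy. Words for different secrets differ by a nonzero multiple of some $g+\Gamma z$, which gives distance. ∎

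**Lemma 5.** Share a secret with a $(q,n,K,\rho)$-scheme, and then share each resulting symbol independently with a $(q,n',K',\rho')$-scheme. The result is a $(q,nn',KK',\rho\rho')$-scheme.

*Proof.* The distance bound is immediate. Given a set of fewer than $KK'$ coordinates, call a block heavy if it contains at least $K'$ of them. There are fewer than $K$ heavy blocks.

Conditionally on the outer word, the blocks are independent, and the observed part of each other block has a fixed law. So the conditional law of the observed coordinates depends only on the outer symbols of the heavy blocks. Their joint law does not depend on the secret. ∎

### 3.2 The hard linear program

Fix a $(q,n,K,\rho)$-scheme, an integer $m=T-2\ge1$, and $0<\Delta\le1/q$. Name two symbols $0$ and $1$.

Label the complete $n$-ary tree of depth $m$ as follows. The root receives a secret $\theta_\varnothing\in\{0,1\}$. The children of each node $v$ receive labels $(\theta_{v1},\dots,\theta_{vn})\sim\mu_{\theta_v}$, using fresh randomness. By Lemma 5,
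$$\text{the law of any fewer than }K^m\text{ leaf labels does not depend on }\theta_\varnothing.\tag{1}$$
Each fixed labelling $\theta$ defines one instance.

**The process.** The variables $\xi_2,\dots,\xi_{m+1}$ are independent and uniform on $\{1,\dots,n\}$. They trace a path to a leaf $v$. Then $\xi_T=(U,Y)\in\mathbb A\times\{\pm1\}$ has conditional law
$$\mathbb P(U=u,\,Y=y\mid v)=\frac{1+q\Delta\,y\,\mathbf 1\{u=\theta_v\}}{2q}.\tag{2}$$

**The decisions.** A *bet* is a probability vector on $\mathbb A$, and $e_a$ denotes the point mass at $a$. Let $\kappa=\sqrt{n+1}$ and
$$P=\operatorname{conv}\{(e_a,e_{c_1},\dots,e_{c_n}):\ a\in\mathbb A,\ c\in\mathcal C_a\}.$$
For $t\le m$ the decision is $x_t=(x_t^{(0)},\dots,x_t^{(n)})\in P/\kappa$. The decision $x_{m+1}$ is a bet, and $x_T=0$. All decisions have norm at most 1 and dimension at most $D=q(n+1)$. We pad them with zeros as needed.

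The coupling constraints are
$$x_t^{(0)}=x_{t-1}^{(\xi_t)}\quad(2\le t\le m),\qquad x_{m+1}/\kappa=x_m^{(\xi_{m+1})}.$$
Thus each node inherits a bet on its own label and splits it into bets on its children's labels. Every bet can be split, so recourse is relatively complete.

**The cost.** The only cost is $-Y\,x_{m+1}(U)$, paid at stage $T$. Its conditional mean at leaf $v$ is $-\Delta\,x_{m+1}(\theta_v)$.

The costs and constraints do not depend on $\theta$. Only the law (2) does.

**Lemma 6.** For $2\le t\le T-1$, the function $Q_t(\cdot,h)$ is affine and $\Delta\sqrt D$-Lipschitz on $P/\kappa$. For feasible $x_1$, with $p=\kappa x_1^{(0)}$,
$$F(x_1)-\min F\ge\Delta\rho^m\,(1-p(\theta_\varnothing)).$$

*Proof.* Define $w_v(a)=\mathbf 1\{a\ne\theta_v\}$ at leaves, and
$$w_v(a)=\min_{c\in\mathcal C_a}\frac1n\sum_{i=1}^n w_{vi}(c_i)$$
at internal nodes. Induction on the height $j$ of $v$, using the distance property, gives
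$$w_v(\theta_v)=0,\qquad \rho^j\le w_v(a)\le1\quad(a\ne\theta_v).$$

We claim that the optimal expected cost at $v$ with inherited bet $p$ is
$$-\Delta+\Delta\langle w_v,p\rangle.\tag{3}$$
This is clear at leaves. At an internal node, the points of $P$ with first block $p$ are the mixtures of pairs $(a,c)$ in which $a$ has law $p$. By induction the objective is linear in the mixture. It is minimized by choosing the best $c\in\mathcal C_a$ for each $a$, which proves (3).

The inherited bet is $\kappa x_{t-1}^{(\xi_t)}$, and $|w_v|\le\sqrt q$. This gives the Lipschitz bound. Applying (3) at the root gives $\min F=-\Delta$ and the stated inequality. ∎

### 3.3 Adaptive sampling cannot find the secret

The following argument adapts the moment-matching method [11] to adaptive queries.

**Lemma 7.** No algorithm making at most $K^m/(32q\Delta^2)$ calls can output $\theta_\varnothing$ with probability at least $2/3$ under both secrets.

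*Proof.* Calls at internal nodes have a known law and can be simulated with internal randomness. We may therefore assume that the algorithm makes exactly $N\le K^m/(32q\Delta^2)$ calls, at adaptively chosen leaves $v_1,\dots,v_N$.

A transcript consists of the random seed and the answers $(U_j,Y_j)$. Let $\mathbb P_*$ be its law when all answers are independent and uniform. By (2), its law under the labelling $\theta$ has density
$$L_\theta=\prod_{j=1}^N(1+Z_j)=\sum_{S\subseteq\{1,\dots,N\}}Z_S$$
with respect to $\mathbb P_*$, where
$$Z_j=q\Delta\,Y_j\mathbf 1\{U_j=\theta_{v_j}\},\qquad Z_S=\prod_{j\in S}Z_j.$$

*Low-degree terms cancel.* For a fixed transcript the leaves $v_j$ are fixed, and $Z_S$ depends on at most $|S|$ leaf labels. If $|S|<K^m$, then by (1) its average over $\theta$ is the same under both secrets.

*High-degree terms are small.* Fix $\theta$. Under $\mathbb P_*$ and conditionally on the past, $Z_j$ has mean zero and second moment exactly $q\Delta^2$. Conditioning backwards from $j=N$ shows that the $Z_S$ are orthogonal, with $\mathbb E_*Z_S^2=(q\Delta^2)^{|S|}$. Therefore
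$$\mathbb E_*\Big(\sum_{|S|\ge K^m}Z_S\Big)^2=\sum_{r\ge K^m}\binom Nr(q\Delta^2)^r\le\sum_{r\ge1}\Big(\frac e{32}\Big)^r<\frac19.$$

The two averaged densities thus differ by less than $2/3$ in $L^1(\mathbb P_*)$. The total variation distance between the two transcript laws is less than $1/3$, which rules out the claimed test. ∎

**Proposition 8.** Take a $(q,n,K,\rho)$-scheme and put $m=T-2\ge1$, $D=q(n+1)$ and $\Delta=3\varepsilon\rho^{-m}$. Suppose that
$$D\le d,\qquad q\Delta\le1,\qquad D\Delta^2\le1,\qquad mD\Delta^2\le\tfrac23\beta\varepsilon.$$
Then $N(T,d,\varepsilon,\beta)>K^m/(32q\Delta^2)$.

*Proof.* The function $Q_T$ is linear and 1-Lipschitz on $\mathbb R^d$. Apply Lemma 3 at stages $2,\dots,T-1$ with $\ell=\Delta\sqrt D$. The resulting instance belongs to our class, its costs do not depend on $\theta$, and $F-\varepsilon/3\le\tilde F\le F$.

An $\varepsilon$-minimizer of $\tilde F$ is a $4\varepsilon/3$-minimizer of $F$. By Lemma 6 its root bet satisfies $p(\theta_\varnothing)\ge5/9$, so it reveals the secret. Now apply Lemma 7. ∎

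For $\beta=\infty$ the same proof applies directly to the unmodified linear program, which is normalized.

### 3.4 Proof of the lower bound in Theorem 1

Put $M=\min\{d,\varepsilon^{-2},\beta/\varepsilon\}$.

We always have $N\ge c\varepsilon^{-2}$. To see this, take $x_1\in[-1,1]$ and the single cost $\xi_2x_1$, where $\xi_2\in\{\pm1\}$ has mean $\pm2\varepsilon$. An $\varepsilon$-solution determines the sign of the mean, which requires $c\varepsilon^{-2}$ samples. This settles the cases $T=2$ and $M<10^5T^4$.

In the remaining case, apply Lemma 4 with $\gamma=1/T$, a power of two $q\in[16T^2,32T^2)$, and
$$n+1=\Big\lfloor\frac{M}{125\,Tq}\Big\rfloor.$$
Then $\rho^m\ge1/e$, so $\Delta\le9\varepsilon$. We have $D\le d$, and
$$q\Delta\le288T^2M^{-1/2}\le1,\qquad D\Delta^2\le\frac{81M\varepsilon^2}{125T}\le\frac{2}{3T}\min\{1,\beta\varepsilon\}.$$
So Proposition 8 applies. Since $n\ge M/(8000T^3)$, we have $K\ge M/(64000T^4)$. Hence
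$$N>\frac{K^{T-2}}{32q\Delta^2}\ge\frac{M^{T-2}}{(10^5T^4)^{T-1}\,\varepsilon^2}.\qquad∎$$

### 3.5 Proof of Theorem 2

The first assertion follows from §3.4 and the remark after Proposition 8.

**Small stage problems.** Fix an integer $r\ge5$. Apply Lemma 4 with $\gamma=1/2$, $q=64$ and $2^r$ shares, and compose $s$ levels of this scheme. By Lemma 5,
$$n=2^{rs},\qquad K\ge2^{(r-4)s},\qquad\rho=2^{-s}.$$
Here $\Delta=3\varepsilon2^{ms}$. Take the largest $s$ with $128n\Delta^2\le1$. For small $\varepsilon$ we have $s\ge1$, and $2^{(r+2m)s}$ is of order $\varepsilon^{-2}$. Proposition 8, with $d=D$ and $\beta=\infty$, gives the lower bound
$$K^mn/16=\Omega\big(\varepsilon^{-2(T-1)(r-4)/(r+2m)}\big).$$
Choose $r$ large in terms of $T$ and $\eta$.

It remains to describe $P$ by a small linear program. At each internal node of the $s$-level composition tree, introduce a probability vector on the pairs $(a,c)$ of the base scheme. Require that the marginal of $c_i$ at a node equal the marginal of $a$ at its $i$-th child.

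Sampling from the root downwards extends any such family to a distribution on valid labellings. So the root and leaf marginals range exactly over $P$. This description has $O_r(n)=O(\varepsilon^{-2})$ variables and constraints. The auxiliary variables carry no cost and do not enter other stages.

**Constant accuracy.** For $m\ge2$, take $\gamma=1/m$, a power of two $q\in[16m^2,32m^2)$, $n=8m$ and $\Delta=1/q$. Then $K=2$, $\rho^m\ge1/4$ and $D\Delta^2\le1$.

At stage 1, choose $z\in[0,1]$, and copy it to all later stages. Then run $q$ copies of the program of §3.2 in succession. All copies use the same labelling and independent randomness, and each has its root bet constrained to equal $(1-z)e_0+ze_1$. This takes $1+q(m+2)$ stages. Choose $m$ of order $T^{1/3}$ so that this is at most $T$, and pad with trivial stages. The dimension is $D+1\le8T$.

By (3), every cost-to-go function is affine on its feasible set. Its slope in $z$ is at most $q\Delta=1$, and its slope in the other variables is at most 1. Also
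$$F(z)-\min F\ge|z-\theta_\varnothing|/4.$$
Dividing decisions by $\sqrt2$ and costs by 2 normalizes the program. A $1/20$-solution then has $|z-\theta_\varnothing|\le2/5$, so it reveals the secret.

Every copy has the same leaf laws (2). By Lemma 7, more than $2^mq/32\ge2^m$ calls are needed.

**Constant dimension.** Take $\gamma=1/2$, $q=64$ and $n=127$. Then $D=2^{13}$, $K=8$ and $\Delta=3\cdot2^m\varepsilon\le2^{-7}$. Proposition 8 gives the bound $c\,2^m\varepsilon^{-2}$. ∎

## 4. Dimension-free upper bounds

We pass inexact cuts backwards through the stages, following the ideas of [2, 6]. In this section $n$ denotes a number of iterations.

### 4.1 A proximal inequality

Let $V$ be convex and 1-Lipschitz, and let $\sigma\ge1$. A *$(\sigma,b)$-oracle* for $V$ takes $y\in B$ and returns a random vector $G$ such that $\mathbb E|G|^2\le\sigma^2$ and
$$V(y')\ge V(y)+\langle\mathbb EG,y'-y\rangle-b\qquad\text{for all }y'\in B.$$

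Let $\varphi_1,\dots,\varphi_n$ be proper closed convex functions with domains in $B$, possibly depending on the past. Put $y_0=0$ and $\tau=1/(2\sigma\sqrt n)$. Obtain $G_k$ from the oracle at $y_{k-1}$, and set
$$y_k=\arg\min_y\Big\{\varphi_k(y)+\langle G_k,y\rangle+\frac{|y-y_{k-1}|^2}{2\tau}\Big\}.\tag{4}$$
Write $\zeta_k=\mathbb E[G_k\mid\text{past}]-G_k$.

**Lemma 9.** For every $y\in B$,
$$\frac1n\sum_k(\varphi_k+V)(y_k)\le\frac1n\sum_k(\varphi_k+V)(y)+R(y),$$
where
$$R(y)=b+\frac1{2\tau n}+\frac\tau{2n}\sum_k(1+|G_k|)^2+\frac1n\sum_k\langle\zeta_k,y_{k-1}-y\rangle.$$
Moreover, $\mathbb E\sup_BR\le b+3\sigma/\sqrt n$.

*Proof.* Put $r_k=|y_k-y_{k-1}|$. Strong convexity in (4) gives
$$\varphi_k(y_k)+\langle G_k,y_k-y\rangle\le\varphi_k(y)+\frac{|y-y_{k-1}|^2-|y-y_k|^2-r_k^2}{2\tau}.$$
The Lipschitz and oracle properties give
$$V(y_k)\le V(y)+\langle G_k,y_k-y\rangle+(1+|G_k|)r_k+\langle\zeta_k,y_{k-1}-y\rangle+b.$$
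Add these inequalities, maximize over $r_k$, and sum over $k$ to get the first claim.

For the second, use $\mathbb E(1+|G_k|)^2\le4\sigma^2$, $\mathbb E\langle\zeta_k,y_{k-1}\rangle=0$ and $\mathbb E|\sum_k\zeta_k|\le\sigma\sqrt n$. ∎

### 4.2 Computing cuts

Fix a stage $t\ge2$, a history and a point $x\in B$. Abbreviate $Q=Q_t$, $f=f_t$ and $V=V_{t+1}$. For $\lambda\in B$ define
$$\operatorname{err}(\lambda)=\max_{|u-x|\le2}\{Q(x)+\langle\lambda,u-x\rangle-Q(u)\}.$$
A *$\delta$-cut* is a random $\lambda\in B$ with $\mathbb E\operatorname{err}(\lambda)\le\delta$.

If $\beta<\infty$, take $u=x+(\lambda-\nabla Q(x))/\beta$, which is admissible because $\beta\ge1$. Smoothness gives
$$|\lambda-\nabla Q(x)|^2\le2\beta\operatorname{err}(\lambda).\tag{5}$$

**Lemma 10.** With $n$ uses of a $(\sigma,b)$-oracle for $V_{t+1}$, one can compute a $(b+5\sigma/\sqrt n)$-cut at stage $t\ge2$. At stage 1, one can compute a point whose expected suboptimality is at most $b+5\sigma/\sqrt n$.

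*Proof.* At stage 1, apply Lemma 9 with $\varphi_k=f_1$ and average the iterates.

For $t\ge2$, start with $\lambda_1=0$ and run (4) with
$$\varphi_k(y)=\min_{|u-x|\le2}\{f(u,y)+\langle\lambda_k,x-u\rangle\}.$$
Let $u_k$ attain this minimum at $y_k$. Let $\lambda_{k+1}$ be the projection of $\lambda_k+(x-u_k)/(2\sqrt n)$ onto $B$. Return the average $\bar\lambda$ of $\lambda_1,\dots,\lambda_n$.

Choose $\lambda_*\in\partial Q(x)\subset B$. Telescoping $|\lambda_k-\lambda_*|^2$ gives
$$\sum_k\langle\lambda_*-\lambda_k,x-u_k\rangle\le2\sqrt n.$$
Also,
$$(\varphi_k+V)(y_k)\ge Q(u_k)+\langle\lambda_k,x-u_k\rangle\ge Q(x)-\langle\lambda_*-\lambda_k,x-u_k\rangle.$$
For any $u$ with $|u-x|\le2$, let $y$ attain $Q(u)$. Then $(\varphi_k+V)(y)\le Q(u)+\langle\lambda_k,x-u\rangle$.

Substituting these bounds into Lemma 9 gives $\operatorname{err}(\bar\lambda)\le2/\sqrt n+\sup_BR$. Take expectations. ∎

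### 4.3 The recursion

For $0<\delta\le1$, let $c_t(\delta)$ be the worst-case expected number of samples used to produce a $\delta$-cut at stage $t$. For $t=1$, it is the number used to reach expected suboptimality $\delta$.

The function $Q_T$ is known, so one sample gives a $(1,0)$-oracle for $V_T$. Hence $c_{T-1}(\delta)\le26\delta^{-2}$.

Now let $t\le T-2$. Suppose that $c_{t+1}(\delta)\le A\delta^{-a}$ for all $\delta\le1$, where $A\ge1$ and $2\le a\le2T$. Put $b=(1-1/T)\delta$, and note that $(1-1/T)^{-2T}\le16$.

**Without smoothness.** Sample a child history and compute a $b$-cut there. This is a $(1,b)$-oracle for $V_{t+1}$. Lemma 10 with $n=\lceil(5T/\delta)^2\rceil$ gives $c_t(\delta)\le CT^2A\delta^{-a-2}$. Therefore
$$c_1(\delta)\le(CT^2)^{T-1}\delta^{-2(T-1)}.\tag{6}$$

**With smoothness.** We build a cheaper oracle by randomized multilevel Monte Carlo [12, 13], a device used for biased gradients in [14].

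Put $p_j=\beta b\,2^{3j/2}$, and let $J$ be the least $j\ge0$ with $p_j\ge1/3$. Then $2^Jb\le1$. Sample one child history, and let $\lambda_j$ be a $2^jb$-cut at that child for $0\le j\le J$. For $j<J$, let $I_j$ be Bernoulli$(p_j)$ variables, independent of each other and of everything else. Return
$$G=\lambda_J+\sum_{j<J}\frac{I_j}{p_j}(\lambda_j-\lambda_{j+1})=\lambda_0+\sum_{j<J}\Big(\frac{I_j}{p_j}-1\Big)(\lambda_j-\lambda_{j+1}).$$
Only the cuts needed in the first expression are computed.

We have $\mathbb EG=\mathbb E\lambda_0$. By (5), $\mathbb E|\lambda_j-\lambda_{j+1}|^2\le12\beta2^jb$. The second expression then gives
$$\mathbb E|G|^2\le1+12\sum_{j\ge0}2^{-j/2}<49.$$
So $G$ is a $(7,b)$-oracle for $V_{t+1}$.

The cut $\lambda_j$ is computed with probability at most $3p_j$. The expected cost of $G$ is therefore at most
$$1+3\sum_{j\le J}p_jA(2^jb)^{-a}\le12A\beta\,b^{1-a},$$
using $a\ge2$. Lemma 10 with $n=\lceil(35T/\delta)^2\rceil$ gives $c_t(\delta)\le CT^2\beta A\delta^{-a-1}$. Hence
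$$c_1(\delta)\le(CT^2)^{T-1}\beta^{T-2}\delta^{-T}.\tag{7}$$

Run either method with $\delta=\varepsilon/6$, and stop it if it exceeds six times its bound on expected cost. By Markov's inequality, it fails with probability at most $1/6+1/6$. Thus (6) and (7) give the two dimension-free upper bounds of Theorem 1.

The proof of (5) uses smoothness beyond the feasible set. Some such assumption is necessary: by Lemma 6, the instances requiring $\varepsilon^{-2(T-1)}$ samples have cost-to-go functions that are affine on their feasible sets.

## 5. The upper bound in low dimension

Here we pass value estimates backwards instead of cuts. We use recursive multilevel Monte Carlo, as in [8], but apply it to entire cost-to-go functions. Keeping the errors sub-Gaussian limits the loss to a factor $\widetilde O(d)$ per stage.

Write $\|Z\|=\inf\{s>0:\mathbb Ee^{Z^2/s^2}\le2\}$. We use Azuma's inequality and two standard facts [15]. For independent variables,
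$$\Big\|\sum_i(Z_i-\mathbb EZ_i)\Big\|^2\le C\sum_i\|Z_i\|^2.\tag{8}$$
For arbitrary variables,
$$\Big\|\max_{i\le k}|Z_i|\Big\|\le C\sqrt{\log(2k)}\,\max_i\|Z_i\|.\tag{9}$$

Put $\bar Q_t(x,h)=Q_t(x,h)-Q_t(0,h)$, and define $\bar V_t$ in the same way. Both are bounded by 1 on $B$. With the history suppressed,
$$\bar Q_t(x)=\Phi(x)-\Phi(0),\qquad\text{where }\ \Phi(x)=\min_y\{f_t(x,y)+\bar V_{t+1}(y)\}.$$

A *$\delta$-estimator* at stage $t\ge2$ takes a history and returns a random function $\hat Q$ such that $\|\hat Q(x)-\bar Q_t(x)\|\le\delta$ for each $x\in B$. One set of samples must serve all $x$. At stage 1, a $\delta$-estimator returns a point $\hat x$ with $\|F(\hat x)-\min F\|\le\delta$.

**Lemma 11.** For $0<\delta\le1$, there is a $\delta$-estimator at stage $t$ using at most $A_t(\delta)\delta^{-2}$ samples, where
$$A_{T-1}(\delta)=C,\qquad A_t(\delta)=Cd\log^3(2/\delta)\,A_{t+1}(\delta/C)\quad(t\le T-2).$$

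*Proof.* **Stage $T-1$.** Draw $2n$ child histories. For each $x$, run (4) with $\varphi_k=f_{T-1}(x,\cdot)$ and $V=\bar V_T$. Take $G_k$ to be a subgradient of $Q_T$ at the $k$-th child, for $k\le n$. Let $\bar y(x)$ be the average iterate.

Apply Lemma 9 with $y$ a minimizer defining $\Phi(x)$. The suboptimality of $\bar y(x)$ is nonnegative. It is at most $2/\sqrt n$ plus an average of $n$ martingale differences bounded by 4. By Azuma's inequality, its norm is at most $C/\sqrt n$. If $T=2$, this finishes the proof.

Otherwise, define $\hat\Phi(x)$ as $f_{T-1}(x,\bar y(x))$ plus the average of $\bar Q_T(\bar y(x),\cdot)$ over the other $n$ children. Applying (8) conditionally on $\bar y(x)$ gives $\|\hat\Phi(x)-\Phi(x)\|\le C/\sqrt n$. Return $\hat\Phi(x)-\hat\Phi(0)$, with $n=\lceil C\delta^{-2}\rceil$.

**Earlier stages.** Let $\alpha=2^{-J}$, with $J$ chosen below. Let $\mathcal N\subset B$ be an $\alpha$-net with at most $(3/\alpha)^d$ points, and let $\pi:B\to\mathcal N$ be a nearest-point map.

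For $0\le j\le J$, define a random function $W_j$ as follows. Sample one child history. Run the stage-$(t+1)$ estimators of accuracies $2^{-j}$ and $2^{-(j-1)}$ at that child, and subtract the second from the first. For $j=0$, subtract zero. For every $y\in B$,
$$\|W_j(y)\|\le3\cdot2^{-j},\qquad\Big|\sum_{j=0}^J\mathbb EW_j(y)-\bar V_{t+1}(y)\Big|\le C\alpha.$$

At level $j$, average $n_j=d(J+1)^24^{J-j}$ independent copies of $W_j$. Let $\hat V$ be the sum of these averages. By (8),
$$\|\hat V(y)-\mathbb E\hat V(y)\|^2\le C\sum_{j=0}^J\frac{4^{-j}}{n_j}=\frac{C\alpha^2}{d(J+1)}.$$
Since $\log(2|\mathcal N|)\le Cd(J+1)$, inequality (9) and the Lipschitz property show that
$$E=\sup_{y\in B}|\hat V(\pi y)-\bar V_{t+1}(y)|\qquad\text{satisfies}\qquad\|E\|\le C\alpha.$$

For $t\ge2$, put $\hat\Phi(x)=\inf_{y\in B}\{f_t(x,y)+\hat V(\pi y)\}$ and return $\hat\Phi(x)-\hat\Phi(0)$. Its error is at most $2E$. For $t=1$, return an $\alpha$-minimizer of $f_1+\hat V\circ\pi$. Its suboptimality is at most $2E+\alpha$. In both cases a suitable $\alpha\in[\delta/C,\delta]$ gives a $\delta$-estimator.

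Since $A_{t+1}$ is nonincreasing, the number of samples is at most
$$\sum_{j=0}^Jn_j\big(1+2\cdot4^jA_{t+1}(\alpha)\big)\le3d(J+1)^3A_{t+1}(\alpha)\,\alpha^{-2}.$$
This is the claimed recursion. ∎

Take $\delta=c\varepsilon$, unroll the recursion and apply Markov's inequality. This gives
$$N(T,d,\varepsilon,\beta)\le C\varepsilon^{-2}(Cd\Lambda^3)^{T-2},$$
and completes the proof of Theorem 1. ∎

## 6. What remains open

The two sides of Theorem 1 differ by a factor $T^{O(T)}$ and, in the low-dimensional regime, by powers of $\log(1/\varepsilon)$.

The theorem counts samples. Its lower bounds also bound the running time of any algorithm in this model, and the methods of Section 4 need only proximal steps on the known stage costs and subgradients of $Q_T$. The method of Section 5, however, uses a net whose size is exponential in $d$. We do not show that its sample bound can be attained with running time polynomial in $d$.
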